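\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.4cm]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{assumption}{Assumption}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\1}{\mathbf 1}
\newcommand{\dd}{\mathrm d}
\newcommand{\cc}{\mathfrak c}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}

\title{The KPZ equation as scaling limit of weakly asymmetric\\ interacting Brownian motions started far from equilibrium}
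\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that weakly asymmetric interacting Brownian motions on $\Z$ converge to the KPZ equation whenever the rescaled initial heights converge locally uniformly and satisfy a growth condition at infinity. The potential need not be convex. The initial state may be deterministic, and we assume no bound on its entropy or density and no H\"older regularity. This extends the stationary theorem of Diehl, Gubinelli and Perkowski to general initial data, for the same class of potentials. The proof combines a local estimate of the entropy production, an approximate maximum principle and the Cole--Hopf transform.
\end{abstract}

\section{Introduction}

According to the weak KPZ universality conjecture, a one-dimensional random interface whose dynamics are close to reversible is described on large scales by the KPZ equation. Two kinds of microscopic information should disappear in the limit: the details of the interaction, and the details of the initial state. This paper is about the second kind, for the system
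\begin{equation}\label{eq:model}
 \dd\phi_t(x)=\{pV'(u_t(x+1))-qV'(u_t(x))\}\dd t+\dd W_t(x),\qquad u_t(x):=\phi_t(x)-\phi_t(x-1).
\end{equation}
Here $x\in\Z$, the $W(x)$ are independent standard Brownian motions, and
\[
 p=\tfrac12(1+\alpha),\qquad q=\tfrac12(1-\alpha),\qquad \alpha=n^{-1/2}.
\]

Convergence to the KPZ equation was first proved by Bertini and Giacomin \cite{BG}, for a model that is linearized exactly by the Cole--Hopf transform. Pathwise methods cover semilinear models \cite{HQ}, but \eqref{eq:model} is quasilinear. Diehl, Gubinelli and Perkowski \cite{DGP} treated it by means of energy solutions \cite{GJ,GP}, assuming that $u_0$ is distributed according to an invariant product measure. See \cite{BBR} for a recent stationary result with singular interactions, and \cite{CY} for non-equilibrium fluctuations in the symmetric case.

The results closest to ours are due to Yang. In \cite{Y2} he studies \eqref{eq:model} on a torus of $n$ sites, with a uniformly convex potential that may depend on time. He assumes that the initial relative entropy is at most $n^{3/4-\gamma}$ and that the solution obeys an a priori regularity bound. In \cite{Y3} he works on the line and allows non-convex potentials, with a different, polynomial asymmetry. There the initial law has a density bounded by $n^{1/3-\gamma}$ with respect to the invariant measure and satisfies H\"older moment bounds. A density bound is also assumed in the half-space result \cite{Y4}. By conditioning the invariant measure, these results reach general initial conditions for the \emph{limit} equation, but the microscopic state has to stay close to equilibrium. The flat state $\phi_0\equiv0$ is excluded, and \cite[Section~2]{Y3} points out that it is unclear whether the density assumption can be removed for general potentials. Comparison principles give another way to leave stationarity \cite{Y1}, but \eqref{eq:model} has one only if $V$ is convex.

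\bigskip

We show that for \eqref{eq:model} no closeness to equilibrium is needed. Our class of potentials is that of \cite{DGP}.

\begin{assumption}[V]
$V=V_0+V_1$, where $V_0\in C^2$ satisfies $C^{-1}\le V_0''\le C$ for some $C>0$, and $V_1\in C^2_b$.
\end{assumption}

We normalize $V$ so that $\nu(\dd u)=e^{-V(u)}\dd u$ is a centered probability measure. This is no restriction. To study fluctuations around the slope $v_0$ with chemical potential $\lambda_0$, replace $\phi_t(x)$ by $\phi_t(x)-v_0x-\alpha\lambda_0t$ and $V(u)$ by $V(u+v_0)-\lambda_0u+\mathrm{const}$. Let $\sigma^2$ and $m_3$ be the second and third moments of $\nu$, and let $\theta=-m_3/\sigma^4$. We interpolate lattice functions linearly and define
\[
 h^n(\tau,X):=n^{-1/2}\phi_{n^2\tau}\big(nX-n^{3/2}\sigma^{-2}\tau\big)-\frac{\theta^3\sigma^2}{24}\tau,\qquad h^n_0:=h^n(0,\cdot).
\]
The limit will be the KPZ equation
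\begin{equation}\label{eq:kpz}
 \partial_\tau h=\frac1{2\sigma^2}\Delta h-\frac{m_3}{2\sigma^6}\big(|\nabla h|^2-\infty\big)+\xi,
\end{equation}
where $\xi$ is a space-time white noise. We use the Cole--Hopf solution, for which $e^{\theta h}$ solves $\partial_\tau e^{\theta h}=(2\sigma^2)^{-1}\Delta e^{\theta h}+\theta e^{\theta h}\xi$. If $\theta=0$, then \eqref{eq:kpz} is the additive stochastic heat equation. The following condition restricts only the behavior at infinity.

\begin{assumption}[G]
For every $\kappa>0$ there is a tight sequence $(K_n)$ of random variables such that
\[
 |h_0^n(X)-h_0^n(X')|\le K_n(1+|X-X'|)+\kappa\log(1+|X|),\qquad X,X'\in\R .
\]
\end{assumption}

\begin{theorem}\label{thm:main}
Let $V$ satisfy Assumption (V). Suppose that $h_0^n$ is independent of $W$, satisfies Assumption (G), and converges in law in $C(\R)$ to $h_0$. Then $h^n$ converges in law in $C([0,\infty)\times\R)$ to the solution of \eqref{eq:kpz} with initial condition $h_0$. Both spaces carry the topology of locally uniform convergence.

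If finitely many such initial conditions converge jointly and are driven by the same $W$, then the solutions converge jointly, and the limits are driven by the same $\xi$.
\end{theorem}

\begin{corollary}\label{cor:convex}
If in addition $V$ is convex, then (G) can be replaced by the condition $|h_0^n(X)|\le K_n(1+|X|)$ with $(K_n)$ tight.
\end{corollary}

\begin{remark}
The theorem applies to $\phi_0(x)=n^{1/2}h_0(x/n)+e_n(x)$ for every uniformly continuous $h_0$ and all errors with $\sup_x|e_n(x)|=o(n^{1/2})$. So the flat state is allowed, and so are states whose gradient diverges at every site.

It also applies to the stationary state. Since $\nu$ is sub-Gaussian, the probability that $h_0^n$ oscillates by more than $Kd+\kappa\log(1+|X|)$ on $[X-d,X+d]$ is then at most $Ce^{-cK^2d}(1+|X|)^{-cK\kappa}$. Summing over integers $X$ and $d\ge1$ gives (G). Differentiating in space, we recover the Burgers limit of \cite{DGP}.
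\end{remark}

\begin{remark}
We expect Corollary~\ref{cor:convex} to hold without convexity, but we cannot prove this. Wedges with microscopic slopes of order one and potentials with unbounded $V''$ are not covered either. The other drifts and the time-dependent potentials of \cite{Y2,Y3} are not considered here.
\end{remark}

The proof is a bootstrap. As long as the heights oscillate by at most $n^{1/2}\log n$ over $n$ sites, the dynamics destroy entropy at a known rate, whatever the initial state. The resulting bound on the entropy production yields a second order Boltzmann--Gibbs principle on scales much larger than $n^{1/2}$. Hence the smoothed Cole--Hopf transform is close to the solution of a lattice stochastic heat equation, which in turn controls the oscillation of the heights. The scale $n^{1/2}$ is critical for this argument, because slopes of order one are possible there. We pass through it with an approximate maximum principle that holds without convexity. The same principle handles the initial layer.

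Several ingredients are borrowed. The use of a Cole--Hopf transform whose errors vanish only after averaging, the one-sided blocks, and the comparison of a smoothed transform with a lattice heat equation follow Yang \cite{Y2,Y3}; see also \cite{DT}. The dyadic scheme is from \cite{GJ}. The weighted sum of local entropies goes back to Fritz \cite{Fr}, the one-block estimate to \cite{GPV}, and the splitting of the entropy into a coarse and a fine part to \cite{GOVW}. What is new is the entropy estimate in terms of the height oscillation alone, the maximum principle, and the bootstrap that joins them.

Section~\ref{sec:CH} collects facts on canonical measures and computes the Cole--Hopf transform. Section~\ref{sec:BG} contains the entropy estimate and the Boltzmann--Gibbs principle, and Section~\ref{sec:conv} the proof of convergence. The two appendices deal with the periodic approximation and the lattice heat equation.

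\paragraph{Notation}
We fix a time horizon $T$, the exponent $\delta=10^{-4}$, and a number $\kappa>0$ that is sufficiently small in terms of $V$ and $\delta$. We write $A\prec B$ if $|A|\le n^{C\kappa}B$ for all large $n$, where $C$ depends only on $V$. In particular, constants and powers of $\log n$ are $\prec1$. A quantity is \emph{negligible} if it is $O(n^{-D})$ for every $D$. A statement holds \emph{with high probability (w.h.p.) on an event} $\Omega$ if the probability that $\Omega$ occurs and the statement fails is negligible. All bounds are uniform in the space-time parameters, so polynomially many such statements hold simultaneously. We write $\bar u_r(x)=(\phi(x+r)-\phi(x))/r$ and $\eta_x=V'(u(x))$.

\section{Canonical measures and the Cole--Hopf transform}\label{sec:CH}

Let $\rho(\lambda)=\log\int e^{\lambda u}\dd\nu$ and $\dd\nu_\lambda=e^{\lambda u-\rho(\lambda)}\dd\nu$, and let $v\mapsto\lambda(v)$ be the inverse of $\rho'$. The canonical measure $\nu_{r,v}$ is the law of $r$ independent variables with law $\nu$, conditioned to have average $v$. For $F\colon\R\to\R$ put
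\[
 \hat F(v)=\int F\,\dd\nu_{\lambda(v)},\qquad F_r(v)=\int F(u_1)\,\dd\nu_{r,v}.
\]
We use the following known consequences of Assumption (V).

\begin{lemma}\label{lem:static}
The following statements hold uniformly in $v$, $\lambda$ and $r$, with $r$ larger than a constant in ii.\ and iii.
\begin{enumerate}
\item[i.] \cite{MO} The measure $\nu_{r,v}$ satisfies a logarithmic Sobolev inequality for the Euclidean gradient, with a uniform constant.
\item[ii.] \cite[Section 2]{Ca} We have $C^{-1}\le\rho''\le C$, and each centered moment of $\nu_\lambda$ is bounded. The density of $\nu_{\lambda(v)}^{*r}$ at $rv$ is at least $cr^{-1/2}$.
\item[iii.] \cite[Corollary B.3 and the proof following it]{DGP} If $F$ has variance at most $1$ under $\nu_{\lambda(v)}$, then the first three derivatives of $\hat F$ at $v$ are bounded, and
\[
 \Big|F_r(v)-\hat F(v)+\frac{\rho''(\lambda(v))}{2r}\hat F''(v)\Big|\lesssim r^{-3/2}.
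\]
\end{enumerate}
\end{lemma}

By i.\ and Herbst's argument, a $1$-Lipschitz function deviates from its mean under $\nu_{r,v}$ by more than $y$ with probability at most $2e^{-cy^2}$. The same holds under $\nu_\lambda$, by the Bakry--\'Emery and Holley--Stroock criteria. From ii.\ we get
\begin{equation}\label{eq:conv}
 \lambda(v)v\ge c\lambda(v)^2,\qquad \nu^{*r}(y)\ge cr^{-1/2}e^{-Cy^2/r}.
\end{equation}
We also use the integration by parts formula $\int V'g\,\dd\nu_\lambda=\int(\lambda g+g')\dd\nu_\lambda$.

Let $\beta=\theta\alpha$ and $\Xi(z)=(e^{\theta z}-1)/\theta$. If $\theta=0$, this and all similar quotients are defined by continuity.

\begin{lemma}\label{lem:CH}
There are constants $a_\pm$, $\omega$ and functions $G,J$, all depending on $n$, with the following properties. Let $\psi_t=\alpha(\phi_t-\omega t)$, $Z=\Xi(\psi)$ and
\[
 \cA f(x)=a_+(f(x+1)-f(x))+a_-(f(x-1)-f(x)).
\]
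Then
\begin{align}\label{eq:CH}
 \dd Z(x)={}&\cA Z(x)\dd t+\alpha(1+\theta Z(x))\dd W(x)\notag\\
 &+\alpha\big\{(1+\theta Z(x))(G+J)(u(x+1))-(1+\theta Z(x-1))J(u(x))\big\}\dd t .
\end{align}
The constants satisfy
\begin{equation}\label{eq:constants}
 a_\pm=\frac1{2\sigma^2}+O(\alpha),\qquad \cc:=a_+-a_-=\frac\alpha{\sigma^2}+O(\alpha^3),\qquad \omega=\frac{\theta^3\sigma^2}{24}\alpha^3+O(\alpha^4).
\end{equation}
Both $F=J$ and $F=G/\alpha$ satisfy
\begin{equation}\label{eq:F}
 |F(u)|\lesssim(1+u^2)e^{|\beta u|},\qquad \hat F(0)=\hat F'(0)=0,
\end{equation}
and for $F=G/\alpha$ we also have $\hat F''(0)=O(\alpha)$.
\end{lemma}

\begin{proof}
Put $e(u)=(e^{\beta u}-1)/\beta$, $a=\beta/\rho'(\beta)$ and $M(\lambda)=e^{\rho(\lambda+\beta)-\rho(\lambda)}$, and write $M_0=M(0)$. Define
\begin{gather*}
 a_+=pa/M_0,\qquad a_-=qaM_0,\qquad k_+=-a_+(M_0-1)/\beta,\qquad k_-=q\beta-qa(M_0-1)/\beta,\\
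 J_+=pV'-a_+e-k_+,\qquad J=(qV'-k_-)e^{\beta u}-a_-e,\qquad G=J_+-J,
\end{gather*}
and $\omega=k_+-k_-+\beta/2$. Since $Z(x+1)-Z(x)=\alpha(1+\theta Z(x))e(u(x+1))$, It\^o's formula gives \eqref{eq:CH}. Integration by parts gives
\[
 \int J_+\dd\nu_\lambda=p\lambda-a_+\frac{M(\lambda)-M_0}\beta,\qquad \int J\dd\nu_\lambda=q\lambda M(\lambda)-qa\frac{M(\lambda)-M_0}\beta .
\]
As $M'(0)=M_0\beta/a$, both expressions vanish at $\lambda=0$ together with their first derivatives. The second derivative of their difference at $0$ is
\[
 -(a_+-qa)M''(0)/\beta-2qM'(0)=-\alpha m_3/\sigma^2-\beta\sigma^2+O(\alpha^2)=O(\alpha^2),
\]
by the choice of $\theta$. The bound in \eqref{eq:F} follows from $G=(\alpha-q\beta e)V'-\cc e+k_-e^{\beta u}-k_+$ and $k_\pm=O(\alpha)$. Finally,
\[
 \cc=a\big(\alpha\cosh\rho(\beta)-\sinh\rho(\beta)\big),\qquad \omega=\frac{\alpha\beta}2+\frac{\cosh\rho(\beta)-1-\alpha\sinh\rho(\beta)}{\rho'(\beta)} .
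\]
Inserting $\rho(\beta)=\sigma^2\beta^2/2+m_3\beta^3/6+O(\beta^4)$ and $m_3=-\theta\sigma^4$ gives \eqref{eq:constants}.
\end{proof}

By Appendix~\ref{app:periodic} it is enough to study a periodic system. Until Section~\ref{sec:limit} we therefore assume that $\phi_0$ is deterministic, that $\phi_0$ and $W$ have period $N=4n^3$, and that for some constant $K$
\begin{equation}\label{eq:data}
 |\psi_0(x)-\psi_0(y)|\le\kappa\log n+K|x-y|/n,\qquad x,y\in\R.
\end{equation}
Our estimates are uniform over such data. So we may translate the lattice and add a constant to $\phi_0$ whenever convenient. For $t\le Tn^2$ define the event
\[
 \Omega_t=\big\{|\psi_s(x)-\psi_0(x+\cc s)|\le10\kappa\log n\ \text{ for all } s\le t,\ x\in\Z\big\}.
\]
On $\Omega_t$ we have, for $s\le t$ and large $n$,
\begin{equation}\label{eq:osc}
 |\psi_s(x)-\psi_s(y)|\le21\kappa\log n+K\frac{|x-y|}n,\qquad \sup_{|x-y|\le2n}|\phi_s(x)-\phi_s(y)|\le n^{1/2}\log n .
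\end{equation}
In particular $e^{|\beta u_s(x)|}\prec1$. We will prove estimates on $\Omega_t$, and then use them to show that $\Omega_{Tn^2}$ holds w.h.p.

\section{Second order Boltzmann--Gibbs principle}\label{sec:BG}

\subsection{Local entropy production}

Entropy methods bound expectations, whereas we need bounds that hold w.h.p. We obtain these by conditioning. Let $(\cF_t)$ be the filtration of $W$. Call $\Q$ a \emph{conditioned law} if $\Q=\PP(\,\cdot\,|B)$ for some $B\in\cF_t$ with $B\subset\Omega_t$ and $\PP(B)\ge n^{-D}$. Here $D$ is arbitrary but fixed, and the threshold for $n$ in $\prec$ may depend on it. For an $\cF_t$-measurable variable $X$ and deterministic $\Theta$ we have
\begin{equation}\label{eq:principle}
 \E_\Q X\prec\Theta\ \text{ for all conditioned laws}\quad\Longrightarrow\quad X\prec\Theta\ \text{ w.h.p.\ on }\Omega_t .
\end{equation}
Indeed, otherwise we could take $B=\Omega_t\cap\{\pm X>n^{C'\kappa}\Theta\}$ with $C'$ larger than the exponent on the left.

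Fix a conditioned law. Consider the conditional law under $\Q$ of $(u_s(x+1),\dots,u_s(x+r))$ given $\phi_s(x)$ and $\phi_s(x+r)$. Let $\cD_{x,r}(s)$ be the expectation of its relative entropy with respect to $\nu_{r,\bar u_r(x)}$. For a function $\Phi$ of $\phi_s(x),\dots,\phi_s(x+r)$, let $\overline\Phi$ be its canonical average with the two end heights held fixed. Pinsker's inequality and the entropy inequality give
\begin{equation}\label{eq:entineq}
 |\E_\Q[\Phi-\overline\Phi]|\le\|\Phi\|_\infty(2\cD_{x,r})^{1/2},\qquad \E_\Q\Phi\le\cD_{x,r}+\E_\Q\log\overline{e^\Phi}.
\end{equation}

\begin{proposition}\label{prop:entropy}
Let $n^{1/3}\le\ell\le n$, $\max(\ell,\alpha\ell^2)\le R\lesssim n^2$ and $[s_1,s_2]\subset[\ell^2,t]$. Then for all $2\le r\le R$, all $x_0$ and every conditioned law,
\[
 \int_{s_1}^{s_2}\sum_{|x-x_0|\le R}\cD_{x,r}(s)\dd s\prec r^3\,\frac{Rn}{\ell^2}\Big(1+\frac{s_2-s_1}{\ell^2}\Big).
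\]
\end{proposition}

\begin{proof}
All expectations are under $\Q$. We assume that $x_0=0$ and $\phi_0(0)=0$, and consider times $s\in[1,t]$.

\emph{Step 1: a priori bounds.} The relative entropy of $\Q$ with respect to $\PP$ is at most $D\log n$. By Girsanov's theorem, under $\Q$ the process $W(x)$ is a Brownian motion plus an adapted drift $f_s(x)$, and
\[
 \int_0^t\varepsilon(s)\dd s\le2D\log n,\qquad \varepsilon(s):=\sum_{0\le x<N}\E f_s(x)^2 .
\]
For a set $\Gamma$ of sites within one period, let $\varrho_\Gamma$ be the Lebesgue density of $\phi_s|_\Gamma$. Given $\cF_{s-n^{-2}}$, compare its law with a Gaussian of variance $n^{-2}$. By Girsanov's theorem and \eqref{eq:osc}, the expected relative entropy is at most $C(|\Gamma|+D\log n)$. Convexity then gives
\begin{equation}\label{eq:leb}
 \int\varrho_\Gamma\log\varrho_\Gamma\le C_D|\Gamma|\log n .
\end{equation}
For an interval $\Lambda=[y,z]$ put
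\[
 U=\sum_{y<x\le z}V(u(x)),\qquad H_\Lambda=\int\varrho_\Lambda\log\varrho_\Lambda+\E U .
\]
By the chain rule, $H_{[y,z+1]}-H_{[y,z]}$ is the expected relative entropy, with respect to $\nu$, of the law of $u(z+1)$ given $\phi|_\Lambda$. The same holds at the left end. So $H_\Lambda$ increases with $\Lambda$. Write $H_k=H_{[-k,k]}$. Since $|\phi_s|\le n^4$, we have $|H_0|\le C_D\log n$. Also $H_k\le n^5$ for $k\le n^3$.

\emph{Step 2: the entropy balance in an interval.} Let $y<z$, and define for $x\in\Lambda$
\[
 S_x^\Lambda=\partial_x\log\varrho_\Lambda+\E[\eta_x-\eta_{x+1}\mid\phi|_\Lambda],\qquad \mu_+=\E[\eta_{z+1}\mid\phi|_\Lambda],\qquad \mu_-=\E[\eta_y\mid\phi|_\Lambda].
\]
If $\Lambda\subset\Lambda'$, then $S_x^\Lambda=\E[S_x^{\Lambda'}\mid\phi|_\Lambda]$. Hence $\E(S_x^\Lambda)^2$ increases with $\Lambda$. The vector $\tilde S=\nabla\log\varrho_\Lambda+\nabla U$ agrees with $S=S^\Lambda$, except that $\tilde S_z=S_z+\mu_+$ and $\tilde S_y=S_y-\mu_-$.

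We use the entropy identity for an It\^o process with unit diffusion matrix and square integrable drift $\mathbf b$. If it has bounded second moments and finite initial entropy, then its Fisher information is integrable in time, and $\int\varrho\log\varrho$ is absolutely continuous with derivative $\E[(\mathbf b-\frac12\nabla\log\varrho)\cdot\nabla\log\varrho]$. See \cite{Fo}, or \cite[Section 7.4]{BKRS} together with the chain rule in \cite[Chapter 10]{AGS}. Adding the derivative of $\E U$, we get
\[
 H_\Lambda'=\E[(\mathbf b+\tfrac12\nabla U-\tfrac12\tilde S)\cdot\tilde S].
\]
For the process $\phi|_\Lambda$,
\[
 \mathbf b_x+\tfrac12\partial_xU=A_x+p\eta_{z+1}\1_{x=z}-q\eta_y\1_{x=y}+f(x),\qquad A_x=\tfrac\alpha2(\eta_x\1_{x>y}+\eta_{x+1}\1_{x<z}).
\]
Both $\operatorname{div}A$ and $A\cdot\nabla U$ are telescoping sums that vanish, so $\E[A\cdot\tilde S]=0$. Expanding the remaining terms gives
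\begin{equation}\label{eq:balance}
 H_\Lambda'=\E\Big[-\tfrac12|S|^2-qS_z\mu_++pS_y\mu_-+\tfrac\alpha2(\mu_+^2-\mu_-^2)+f\cdot S+f(z)\mu_+-f(y)\mu_-\Big].
\end{equation}
Under $\nu$ the function $V'$ is centered and sub-Gaussian. By the entropy inequality, for $\Lambda=[-k,k]$,
\begin{equation}\label{eq:mu}
 \E[\mu_+^2+\mu_-^2]\lesssim H_{k+1}-H_k .
\end{equation}

\emph{Step 3: a weighted sum over intervals.} Let $k_*=\lfloor n^{5/2}\rfloor$, and let $w_k$, $1\le k\le k_*$, be probability weights proportional to $e^{-k/R}$. Attach an index $k$ to quantities that belong to $[-k,k]$, and put
\[
 I_k=\E|S^k|^2,\qquad \cH=\sum_kw_kH_k,\qquad \cI=\sum_kw_kI_k .
\]
For $k\le k_*-R$ we have $w_k\lesssim R^{-1}\sum_{j=k}^{k_*}w_j$. By the monotonicity in Step 2, and by \eqref{eq:mu} and summation by parts,
\[
 \sum_{k\le k_*-R}w_k\E\big[(S_k^k)^2+(S_{-k}^k)^2\big]\lesssim\frac{\cI}R,\qquad \sum_kw_k\E\big[(\mu_+^k)^2+(\mu_-^k)^2\big]\lesssim\frac{\cH-H_0}R+\text{negligible}.
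\]
Now sum \eqref{eq:balance} with the weights $w_k$, and bound the products as follows.
\begin{itemize}
\item For $k\le k_*-R$ use $|S_{\pm k}\mu_\pm|\le cRS_{\pm k}^2+\mu_\pm^2/(cR)$ with a small constant $c$.
\item For $k>k_*-R$ use $|S_{\pm k}\mu_\pm|\le S_{\pm k}^2/16+4\mu_\pm^2$. Here $w_k\mu_\pm^2$ is negligible.
\item Use $|f\cdot S|\le|S|^2/16+4|f|^2$ and $|f(\pm k)\mu_\pm|\le Rf(\pm k)^2+\mu_\pm^2/R$, and note that $Rw_k\lesssim1$.
\end{itemize}
Since $R^{-2}+\alpha/R\le2\ell^{-2}$, we obtain
\begin{equation}\label{eq:fritz}
 \cH'\le-\tfrac14\cI+C\ell^{-2}(\cH-H_0)+C\varepsilon+n^{-2}.
\end{equation}

\emph{Step 4: the entropy is controlled by its production.} On a block of length $r$, a derivative in an inner height is a difference of two neighboring $u$-derivatives. So Lemma~\ref{lem:static}.i and the discrete Poincar\'e inequality give a logarithmic Sobolev inequality with constant $Cr^2$ in the inner heights. In particular,
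\begin{equation}\label{eq:lsi}
 \cD_{x,r}\lesssim r^2\sum_{x<y<x+r}\E(S_y^\Lambda)^2\qquad\text{if }[x,x+r]\subset\Lambda .
\end{equation}
Let $r_0=\lfloor\ell/\log n\rfloor$ and $k\ge r_0$. Divide $[-k,k]$ into blocks with lengths between $r_0$ and $2r_0$, and let $\Gamma$ be the set of their endpoints. By the chain rule, $H_k$ is the sum of three terms:
\begin{itemize}
\item the expected relative entropy of the inner heights given $\phi|_\Gamma$, with respect to the product of the canonical measures;
\item the integral $\int\varrho_\Gamma\log\varrho_\Gamma$;
\item the sum over all blocks $[x,x+r]$ of $-\E\log\nu^{*r}(\phi(x+r)-\phi(x))$.
\end{itemize}
The first term is at most $Cr_0^2I_k$, by tensorization. By \eqref{eq:leb}, \eqref{eq:conv} and \eqref{eq:osc}, the other two are at most
\[
 C_D\frac k{r_0}\Big(\log n+\frac{n\log^2n}{r_0}\Big)\prec\frac{kn}{\ell^2}.
\]
The indices $k<r_0$ contribute at most a constant times those in $[r_0,2r_0]$, because $H_k-H_0$ is nonnegative and increasing and $r_0\le R$. Hence there is $\Theta$ with $\log n\le\Theta\prec Rn/\ell^2$ and $|H_0|\le\Theta$ such that
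\begin{equation}\label{eq:defective}
 \cH-H_0\le Cr_0^2\cI+\Theta .
\end{equation}

\emph{Step 5: conclusion.} Since $r_0^2/\ell^2\to0$, inserting \eqref{eq:defective} into \eqref{eq:fritz} gives
\begin{equation}\label{eq:diss}
 \cH'\le-\tfrac18\cI+C\Theta\ell^{-2}+C\varepsilon .
\end{equation}
A second use of \eqref{eq:defective} gives $\cH'\le-cr_0^{-2}\cH+Cr_0^{-2}\Theta+C\varepsilon$. We start at time $\ell^2/2$, where $\cH\le n^5$. As $\ell^2/r_0^2\ge\log^2n$, it follows that $|\cH|\le C_D\Theta$ on $[\ell^2,t]$. Integrating \eqref{eq:diss} yields
\[
 \int_{s_1}^{s_2}\cI\,\dd s\le C_D\Theta\big(1+(s_2-s_1)/\ell^2\big).
\]
Finally, \eqref{eq:lsi} and the monotonicity of $I_k$ give $\sum_{|x|\le R}\cD_{x,r}\lesssim r^3I_{\lceil2R\rceil}\lesssim r^3\cI$.
\end{proof}

\subsection{Large gradients}

The next two lemmas show that large local averages are rare. In both, $\ell$, $R$ and $[s_1,s_2]$ are as in Proposition~\ref{prop:entropy}, with $s_2-s_1\le\ell^2$. We use that proposition with $R$ replaced by a constant multiple. Put
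\[
 v_r=n^\kappa r^{-1/2},\qquad T_r(x)=r\,\bar u_r(x)^2\,\1_{|\bar u_r(x)|>v_r}.
\]

\begin{lemma}\label{lem:tail}
If $1\le r\le n^{3/4}$ and $(nr)^{1/2}\le R$, then for every conditioned law
\[
 \int_{s_1}^{s_2}\sum_{|x-x_0|\le R}\E_\Q T_r(x)\,\dd s\prec nr^2\,\frac{Rn}{\ell^2}.
\]
\end{lemma}

\begin{proof}
Let $m=r\lceil(n/r)^{1/2}\rceil$. By \eqref{eq:osc}, $|\bar u_m(x)|\le r^{-1/2}\log n\le v_r/4$. The function
\[
 \Psi=\Big(\sum_{0\le j<m/r}\big(r^{1/2}|\bar u_r(x+jr)|-n^\kappa/2\big)_+^2\Big)^{1/2}
\]
is $1$-Lipschitz in $u$, and $\sum_jT_r(x+jr)\le4\Psi^2\1_{\Psi>n^\kappa/2}$. If $|v|\le v_r/4$, then $\Psi=0$ with $\nu_{m,v}$-probability at least $1/2$, by concentration and a union bound. Hence $\nu_{m,v}(\Psi>y)\le Ce^{-cy^2}$. For small $c'$, the canonical average of $\exp(c'\Psi^2\1_{\Psi>n^\kappa/2})$ thus exceeds $1$ by a negligible amount. By \eqref{eq:entineq},
\[
 \sum_j\E_\Q T_r(x+jr)\lesssim\cD_{x,m}+\text{negligible}.
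\]
Summing over $x$ counts each site $m/r$ times. So Proposition~\ref{prop:entropy} gives the bound $(r/m)m^3Rn/\ell^2$, and $rm^2\lesssim nr^2$.
\end{proof}

Let $\ell_*=\lfloor n^{1/2+4\delta}\rfloor$. Call a site $x$ \emph{rough} at time $s$ if $|\psi_s(y)-\psi_s(x)|>n^{-\delta}$ for some $y$ with $|y-x|\le\ell_*$.

\begin{lemma}\label{lem:rough}
Let $R\ge n^{1/2+6\delta}$. W.h.p.\ on $\Omega_t$, the set of times in $[s_1,s_2]$ at which $[x_0-R,x_0+R]$ contains a rough site has Lebesgue measure $\prec n^{3/2+16\delta}R/\ell^2$.
\end{lemma}

\begin{proof}
Let $m=\lfloor n^{\delta+\kappa}\ell_*\rfloor$. Let $B_x$ be the event that $[x,x+m]$ contains two sites at distance at most $\ell_*$ whose heights $\phi$ differ by more than $n^{1/2-\delta}$. Such a height difference is an $\ell_*^{1/2}$-Lipschitz function of $u$. Its canonical mean is at most $\ell_*|\bar u_m(x)|=o(n^{1/2-\delta})$ in absolute value, by \eqref{eq:osc}. So $B_x$ has canonical probability at most $e^{-2\zeta}$, where $\zeta=cn^{1-2\delta}/\ell_*$.

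By \eqref{eq:entineq} with $\Phi=\zeta\1_{B_x}$, we get $\Q(B_x)\le\cD_{x,m}/\zeta+\text{negligible}$. A rough site causes $B_x$ for at least $m/2$ values of $x$. Therefore the expected measure is $\prec m^2\zeta^{-1}Rn/\ell^2$. Since $m^2/\zeta\prec n^{1/2+16\delta}$, the claim follows from \eqref{eq:principle}.
\end{proof}

\subsection{Derivation of the Boltzmann--Gibbs principle}

\begin{theorem}\label{thm:BG}
Let $2\le L\le n^{1/2}$, $\ell=n^{1/2}L$ and $\ell\le\ell'\lesssim n$, and let $[s_1,s_2]\subset[\ell^2,t]$ have length at most $\ell^2$. Let $g(s,x,z)$ be deterministic and measurable, with
\[
 |g(s,x,z)|\le\bar g(s,x):=\frac1{\ell'}\1_{|x+\cc s-x_1|\le n^\kappa\ell'}
\]
for some $x_1$. Let $F$ satisfy \eqref{eq:F} and $|\hat F''(0)|\lesssim1/L$. Then w.h.p.\ on $\Omega_t$,
\[
 \alpha^2\int_{s_1}^{s_2}\sum_xg(s,x,\phi_s(x))F(u_s(x+1))\dd s\prec L^{-1/4}.
\]
\end{theorem}

\begin{proof}
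By \eqref{eq:principle} it suffices to bound the expectation under a conditioned law. The support of $\bar g$ lies in a fixed interval of length $R=Cn^\kappa(\ell'+\alpha\ell^2)$, and $Rn/(\ell^2\ell')\prec1/L$. Write $\langle\Phi\rangle=\int_{s_1}^{s_2}\sum_x\bar g(s,x)\E_\Q\Phi(s,x)\dd s$. Let $r_*$ be the largest power of $2$ that is at most $L^{3/2}$. For $r\le r_*$, Proposition~\ref{prop:entropy} and Lemma~\ref{lem:tail} give
\begin{equation}\label{eq:three}
 \langle1\rangle\prec\ell^2,\qquad\langle\cD_{\cdot,r}\rangle\prec r^3/L,\qquad\langle T_r\rangle\prec nr^2/L .
\end{equation}

\emph{Truncation.} Let $\tilde F=F\1_{|u|\le n^\kappa}$, so that $\tilde F\prec1$. On $\Omega_t$ we have $(F-\tilde F)(u(x+1))\prec T_1(x)$. Replacing $F$ by $\tilde F$ thus costs $\prec\alpha^2n/L=1/L$.

Put $\Phi_r(v)=\tilde F_r(v)\1_{|v|\le v_r}$, so that $\Phi_1=\tilde F$. We claim that
\begin{equation}\label{eq:Phi}
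 \|\Phi_r\|_\infty\prec r^{-3/2},\qquad r\le r_* .
\end{equation}
This is clear for $r\le n^{2\kappa}$. Otherwise $v_r\le1$. For $|v|\le1$ the norm of $F$ in $L^2(\nu_{\lambda(v)})$ is bounded, and that of $F-\tilde F$ is negligible. So Lemma~\ref{lem:static}.iii and Taylor's formula give
\[
 |\tilde F_r(v)|\lesssim|v|^3+v^2/L+(|v|+1/L)/r+r^{-3/2}.
\]
Since $1/L\le r^{-1/2}$, this proves \eqref{eq:Phi}.

\emph{Doubling the block.} Let $r<r_*$ be a power of $2$, and average $\Phi_r(\bar u_r(x))$ canonically over $[x,x+2r]$. This leaves $g(s,x,\phi(x))$ unchanged. Without the indicator in $\Phi_r$, the average would be $\tilde F_{2r}(\bar u_{2r}(x))$. If $|\bar u_{2r}(x)|\le v_{2r}=v_r/\sqrt2$, then $|\bar u_r(x)|>v_r$ has negligible canonical probability. In that case the average equals $\Phi_{2r}(\bar u_{2r}(x))$ up to a negligible error. Otherwise $\Phi_{2r}(\bar u_{2r}(x))=0$ and $T_{2r}(x)\ge1$.

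By \eqref{eq:entineq}, the Cauchy--Schwarz inequality and \eqref{eq:three}, replacing $\Phi_r(\bar u_r(x))$ by $\Phi_{2r}(\bar u_{2r}(x))$ therefore costs, up to a negligible term,
\[
 \prec\alpha^2r^{-3/2}\big(\langle1\rangle^{1/2}\langle\cD_{\cdot,2r}\rangle^{1/2}+\langle T_{2r}\rangle\big)\prec\frac{\ell}{nL^{1/2}}+\frac{r^{1/2}}L\lesssim L^{-1/4}.
\]
There are $O(\log n)$ such steps. The term that remains at $r=r_*$ is $\prec\alpha^2\ell^2r_*^{-3/2}\lesssim L^{-1/4}$.
\end{proof}

\section{Proof of convergence}\label{sec:conv}

We fix the scales
\[
 b=n^{-40\delta},\qquad t_*=n^{1+30\delta},\qquad R_*=n^{1/2+\kappa}/b .
\]
Note that $t_*=o(n^2)$ and $R_*+\cc t_*=o(n)$. By the \emph{range} of a function on a set we mean the interval between its minimum and its maximum there.

\subsection{An approximate maximum principle}

\begin{proposition}\label{prop:max}
Let $0\le s\le t\le Tn^2$ with $t-s\le2t_*$, and let $x_0\in\Z$. W.h.p.\ on $\Omega_t$, the value $\psi_t(x_0)$ is within $n^{-\delta}$ of the range of $\psi_s$ on $[x_0-R_*,x_0+R_*]$.
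\end{proposition}

\begin{proof}
We prove the upper bound. The lower bound follows in the same way, because $-\phi$ solves \eqref{eq:model} with the potential $V(-\,\cdot)$. Take $x_0=0$ and $\gamma=\alpha/b$, and define
\[
 M=\gamma^{-1}\log\sum_{x\in\Z}e^{\gamma\phi(x)-\alpha|x|},\qquad \pi_x=e^{\gamma\phi(x)-\alpha|x|-\gamma M}.
\]
Then $\pi$ is a probability vector. By \eqref{eq:osc} it gives negligible mass to $\{|x|>R_*\}$, so
\[
 \phi(0)\le M\le\max_{|x|\le R_*}\phi(x)+C\gamma^{-1}\log n .
\]
We have $\alpha\gamma^{-1}=b$, $\alpha\gamma b^2t_*=n^{-10\delta}$ and $\alpha\omega t_*=O(n^{-1/2})$. It therefore suffices to show that $(M_t-M_s)_+\prec\gamma b^2t_*$.

\emph{Step 1: It\^o's formula.} Let $\bar\pi_x=(\pi_{x-1}+\pi_x)/2$ and $z_x=\log(\pi_x/\pi_{x-1})$. Thus $z_x=\gamma u(x)-\varsigma_x\alpha$, where $\varsigma_x=1$ for $x>0$ and $\varsigma_x=-1$ otherwise. The It\^o correction is at most $\gamma/2$, and $p\pi_{x-1}-q\pi_x=\bar\pi_x(\alpha-\tanh(z_x/2))$. Hence the drift of $M$ is at most
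\[
 \sum_x\bar\pi_xd_x,\qquad d_x:=V'(u(x))\big(\alpha-\tanh(z_x/2)\big)+\gamma/2 .
\]
Since $uV'(u)\ge cu^2-C$ and $\alpha\le\gamma$,
\begin{equation}\label{eq:d}
 d_x\le C\gamma-c|u(x)|\min(\gamma|u(x)|,1).
\end{equation}
So the drift is at most $\gamma(C-c\cE)$, where $\cE=\gamma^{-2}\sum_x\bar\pi_x\tanh^2(z_x/2)$. By the Cauchy--Schwarz inequality,
\[
 \max_x\pi_x\le\sum_x|\pi_x-\pi_{x-1}|\le2\gamma\cE^{1/2}.
\]
The quadratic variation of $M$ grows at a rate bounded by the largest $\pi$-mass of a residue class modulo $N$. This is at most $2\gamma\cE^{1/2}+1/N$. The exponential martingale inequality with parameter $b^2$ shows that w.h.p.
\begin{equation}\label{eq:M}
 M_t-M_s\le\int_s^t\Big(\sum_x\bar\pi_xd_x+\gamma b^2\cE^{1/2}\Big)\dd s'+b^{-2}\log^2n+1 .
\end{equation}
The last two terms are $o(\gamma b^2t_*)$. The integrand is always at most $C\gamma$, and it is negative if $\cE$ exceeds a constant $C_0$. When $\cE\le C_0$ we have $\max_x\bar\pi_x\lesssim\gamma$.

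\emph{Step 2: one block.} Let $r=\lceil b^{-4}\rceil$, and divide $\Z$ into the blocks $B=(jr,(j+1)r]$. The sign $\varsigma$ is constant on each of them. Call $B$ \emph{bad} if
\[
 \sum_{x\in B}\bar\pi_xd_x>n^{C_1\kappa}\gamma b^2\sum_{x\in B}\bar\pi_x .
\]
This property depends only on $u|_B$. We claim that for large $C_1$ it has negligible probability under $\nu_{r,v}$, uniformly in $v$.

Outside an event of negligible probability, $|u(x)-v|\le n^\kappa$ on $B$. If $|v|\ge2n^\kappa$, then $d_x\le0$ on $B$ by \eqref{eq:d}, and the block is not bad. Otherwise $|u(x)|\le3n^\kappa$ on $B$. Then $d_x\prec\gamma$, and the weights $\bar\pi_x$ are constant on $B$ up to a relative error $\prec r\gamma\le b^2$. Moreover,
\[
 d_x-\gamma\big\{(1+\varsigma/2)\,b\,\eta_x+\tfrac12(1-u(x)\eta_x)\big\}\prec\gamma^3 .
\]
On $[-4n^\kappa,4n^\kappa]$ the function $uV'(u)$ agrees with a function whose Lipschitz constant is $\prec1$. We apply concentration and Lemma~\ref{lem:static}.iii to this function and to $V'$. Outside an event of negligible probability, the block averages of $\eta_x$ and $u(x)\eta_x$ are then $\lambda(v)$ and $1+\lambda(v)v$, up to errors $\prec r^{-1/2}\le b^2$. By \eqref{eq:conv},
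\[
 (1+\varsigma/2)\,b\lambda(v)-\tfrac12\lambda(v)v\le Cb^2 .
\]
This proves the claim.

\emph{Step 3: counting bad blocks.} Let $\mathcal N$ be the number of bad blocks that meet $[-R_*,R_*]$. By Step 1 and \eqref{eq:d}, the positive part of the integrand in \eqref{eq:M} is $\prec\gamma b^2+\gamma^2r\mathcal N$. The times before $n^{2/3}$ contribute at most $C\gamma n^{2/3}=o(\gamma b^2t_*)$.

For later times, Step 2 and \eqref{eq:entineq} show that $(x,x+r]$ is bad with $\Q$-probability at most $\cD_{x,r}+\text{negligible}$. Proposition~\ref{prop:entropy} with $\ell=n^{1/3}$ and \eqref{eq:principle} give $\int\mathcal N\dd s'\prec r^3R_*n^{-1/3}t_*$ w.h.p.\ on $\Omega_t$. Since $\gamma R_*\prec b^{-2}$, the bad blocks contribute
\[
 \prec\gamma t_*b^{-18}n^{-1/3}\le\gamma b^2t_* .\qedhere
\]
\end{proof}

\subsection{Comparison with the lattice heat equation}

Let $\chi(z)=\ell_*^{-2}(\ell_*-|z|)_+$ and $Y=\chi*Z$. For $t\ge t_*$ let $Z^\circ$ solve
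\begin{equation}\label{eq:lshe}
 \dd Z^\circ(x)=\cA Z^\circ(x)\dd t+\alpha(1+\theta Z^\circ(x))\dd W(x),\qquad Z^\circ_{t_*}=Y_{t_*},
\end{equation}
and put $\psi^\circ=\Xi^{-1}(Z^\circ)$. Adding a constant to $\psi$ adds the same constant to $\Xi^{-1}(Y)$ and to $\psi^\circ$.

Let $\Omega^\circ\in\cF_{t_*}$ be the event that $\Omega_{t_*}$ holds and that, for all $x$, the value $\psi^\circ_{t_*}(x)$ is within $n^{-\delta}$ of the range of $\psi_0$ on $[x-2R_*,x+2R_*]$. By Proposition~\ref{prop:max}, $\Omega^\circ$ holds w.h.p.\ on $\Omega_{t_*}$. By \eqref{eq:data} and Lemma~\ref{lem:tails}, for $t\in[t_*,Tn^2]$ and $x\in\Z$,
\begin{equation}\label{eq:apriori}
 |\psi^\circ_t(x)-\psi_0(x+\cc t)|\le3\kappa\log n\qquad\text{w.h.p.\ on }\Omega^\circ .
\end{equation}

\begin{lemma}\label{lem:compare}
For $t\in[t_*,Tn^2]$ and $x\in\Z$ we have $\Xi^{-1}(Y_t(x))-\psi^\circ_t(x)\prec n^{-\delta}$ w.h.p.\ on $\Omega_t\cap\Omega^\circ$.
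\end{lemma}

\begin{proof}
Assume that $\phi_0(0)=0$, and let $\Pi_s(y)=\exp(K_1|y+\cc s|/n)$ with $K_1=(1+|\theta|)K+1$. On $\Omega_s$ we have $1+|Z_s(y)|+|Y_s(y)|\prec\Pi_s(y)$. We will show that for every $j\ge2$
\begin{equation}\label{eq:goal}
 e(t):=\sup_x\Pi_t(x)^{-1}\big\|\1_{\Omega_t\cap\Omega^\circ}(Y_t(x)-Z_t^\circ(x))\big\|_{L^j}\prec n^{-\delta}.
\end{equation}
This implies the lemma. Indeed, after a translation the given point satisfies $|x+\cc t|\le1$. Markov's inequality with large $j$ then gives $Y_t(x)-Z^\circ_t(x)\prec n^{-\delta}$ w.h.p. By \eqref{eq:apriori} and the definition of $\Omega_t$, the Lipschitz constant of $\Xi^{-1}$ between these two values is $\prec1$.

Fix $(t,x)$, and let $P$ be the transition kernel of $\cA$. Write $k_s(y)=P_{t-s}(y-x)$ and $g_s=\chi*k_s$. By \eqref{eq:CH} and \eqref{eq:lshe},
\[
 Y_t(x)-Z_t^\circ(x)=\mathcal R+\alpha\int_{t_*}^t\sum_y\big\{\theta g_s(Z_s-Y_s)+(g_s-k_s)(1+\theta Y_s)+\theta k_s(Y_s-Z_s^\circ)\big\}(y)\,\dd W_s(y),
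\]
where
\[
 \mathcal R=\alpha\int_{t_*}^t\sum_y(1+\theta Z_s(y))\big\{g_s(y)G(u_s(y+1))-\nabla g_s(y)J(u_s(y+1))\big\}\dd s
\]
and $\nabla g(y)=g(y+1)-g(y)$. With $\ell_s=(t-s+\ell_*^2)^{1/2}$, the bound \eqref{eq:kernel} gives, for every $A>0$,
\begin{equation}\label{eq:g}
 \big(|g_s(y)|+\ell_s|\nabla g_s(y)|\big)\frac{\Pi_s(y)}{\Pi_t(x)}\lesssim_A\frac1{\ell_s}\exp\Big(-A\frac{|y+\cc s-x-\cc t|}{\ell_s}\Big).
\end{equation}

\emph{The remainder.} Divide $[t_*,t]$ into $O(\log n)$ intervals $[s_1,s_2]$ of length at most $n^2$, on each of which $s$ and $\ell_s^2$ vary by at most a factor $2$. On such an interval take $\ell'=\ell_{s_2}$ and $\ell=\min(s_1^{1/2},\ell',n)$. Then $s_2-s_1\le\ell^2$ and $L=\ell n^{-1/2}\gtrsim n^{4\delta}$. By \eqref{eq:g}, the sites with $|y+\cc s-x-\cc t|>n^\kappa\ell'$ contribute a negligible multiple of $\Pi_t(x)$.

To the other sites we apply Theorem~\ref{thm:BG} twice: with $F=G/\alpha$ and the weight $(1+\theta Z_s)g_s$, and with $F=J/L$ and the weight $(1+\theta Z_s)\ell\nabla g_s$. On $\Omega_t$ both weights are $\prec\Pi_t(x)/\ell'$, and we truncate them at that level. This gives $\mathcal R\prec n^{-\delta}\Pi_t(x)$ w.h.p.\ on $\Omega_t$. Since $\mathcal R/\Pi_t(x)$ is bounded by a power of $n$ on $\Omega_t$, the same estimate holds for $\1_{\Omega_t}\mathcal R$ in $L^j$.

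\emph{The stochastic integrals.} On $\Omega_t\cap\Omega^\circ$ we may multiply the integrands by $\1_{\Omega_s\cap\Omega^\circ}$. We then apply \eqref{eq:bdg}, and divide by $\Pi_t(x)$ throughout.

For the first integral, note that $Z_s(y)-Y_s(y)\prec n^{-\delta}\Pi_s(y)$ if $y$ is not rough. Let $\mathcal T$ be the set of times $s\le t$ at which $\Omega_s$ holds and some $y$ with $|y+\cc s-x-\cc t|\le n^{1+\kappa}$ is rough. We cover $[n^{3/2},t]$ by $O(n^{1/2})$ intervals of length $n^{3/2}$. On each we use Lemma~\ref{lem:rough} with $\ell=n^{3/4}$ and $R=3n^{1+\kappa}$, for every integer terminal time. It follows that $|\mathcal T|\prec n^{3/2+16\delta}$ w.h.p. So the bracket in \eqref{eq:bdg} is, w.h.p.\ and hence in $L^{j/2}$,
\[
 \prec\alpha^2\int_{t_*}^t\ell_s^{-1}\big(n^{-2\delta}+\1_{\mathcal T}(s)\big)\dd s\lesssim n^{-2\delta}+\alpha^2|\mathcal T|^{1/2}\prec n^{-2\delta}.
\]
For the second integral, estimate $g_s$ and $k_s$ separately when $t-s\le\ell_*^2$, and use the gradient bound in \eqref{eq:kernel} otherwise. The bracket is
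\[
 \prec\alpha^2\Big(\ell_*+\ell_*^2\int_{\ell_*^2}^\infty s^{-3/2}\dd s\Big)\lesssim n^{-1/2+4\delta}.
\]
The third integral is bounded in terms of $e$ itself. Altogether,
\[
 e(t)^2\le n^{C\kappa-2\delta}+C_{j,K,T}\int_{t_*}^t\frac{e(s)^2}{n(1+t-s)^{1/2}}\dd s .
\]
The function $e$ is bounded for fixed $n$, by the moment bounds in Appendix~\ref{app:she}. After the substitution $t=n^2\tau$, the singular Gronwall lemma gives \eqref{eq:goal}.
\end{proof}

\subsection{Removing the a priori bound}

\begin{proposition}\label{prop:close}
W.h.p.\ the event $\Omega_{Tn^2}\cap\Omega^\circ$ holds, and so do the following statements for all $x\in\Z$ and all $t\le Tn^2$ in the grid $n^{-1}\Z$.
\begin{enumerate}
\item[i.] If $t\le2t_*$, then $\psi_t(x)$ is within $n^{-\delta}$ of the range of $\psi_0$ on $[x-R_*,x+R_*]$.
\item[ii.] If $t>2t_*$, then $\psi_t(x)$ is within $n^{-\delta/2}$ of the range of $\psi^\circ$ on $[t-t_*,t]\times[x-R_*,x+R_*]$.
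\item[iii.] $|\phi_s(x)-\phi_t(x)|\le3$ for $s\in[t,t+1/n]$.
\end{enumerate}
\end{proposition}

\begin{proof}
By periodicity, only polynomially many grid points are involved. So w.h.p.\ none of the exceptional events in Proposition~\ref{prop:max}, Lemma~\ref{lem:rough}, Lemma~\ref{lem:compare} and \eqref{eq:apriori} occurs at any of them. Also w.h.p., $\Omega_{t_*}$ implies $\Omega^\circ$, and every $W(x)$ oscillates by at most $1$ on every grid interval. We work on the intersection of these events and argue by induction over the grid. The event $\Omega_0$ always holds. Suppose that $\Omega_t$ holds.

The drift at time $t$ is $O(n^{1/2}\log n)$ by \eqref{eq:osc}. Since $V'$ is Lipschitz, Gronwall's lemma gives iii. Statement i.\ is Proposition~\ref{prop:max} with $s=0$.

For ii., apply Lemma~\ref{lem:rough} on $[t-t_*/2,t]$, with $\ell^2=t_*$ and $R=R_*$. The times at which $[x-R_*,x+R_*]$ contains a rough site have measure $\prec n^{1+26\delta}$. For small $\kappa$ this is $o(t_*)$, so at some time in $[t-t_*/2,t]$ there is no rough site in this window. Let $s$ be the last grid time before it. By iii.\ and Lemma~\ref{lem:compare}, for $|y-x|\le R_*$,
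\[
 |\psi_s(y)-\psi_s^\circ(y)|\le n^{-\delta}+6\alpha+|\Xi^{-1}(Y_s(y))-\psi_s^\circ(y)|\prec n^{-\delta}.
\]
Proposition~\ref{prop:max} between the times $s$ and $t$ now gives ii., again for small $\kappa$.

In both cases \eqref{eq:data} and \eqref{eq:apriori}, applied at time $s$, show that
\[
 |\psi_t(x)-\psi_0(x+\cc t)|\le5\kappa\log n\qquad\text{for all }x .
\]
Together with iii., this implies $\Omega_{t+1/n}$.
\end{proof}

\subsection{Identification of the limit}\label{sec:limit}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Consider the initial data jointly with the constants in (G) for $\kappa=1,\frac12,\frac13,\dots$. We pass to a subsequence, use Skorokhod's representation, and condition on the data. It then suffices to treat deterministic $h_0^n$ that converge locally uniformly and satisfy (G) with constants independent of $n$. We may fix $T$ and, by Appendix~\ref{app:periodic}, work with the periodic system.

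On $\Omega^\circ$, the functions $X\mapsto\psi^\circ_{t_*}(nX-\cc t_*)$ converge locally uniformly to $h_0$ and are bounded by $C(1+|X|)$. Both statements are uniform on $\Omega^\circ$. We condition on $\cF_{t_*}$ and apply Lemma~\ref{lem:limit}. It shows that
\[
 (\tau,X)\mapsto\psi^\circ_{t_*+n^2\tau}\big(nX-\cc(t_*+n^2\tau)\big)
\]
converges in law to the solution $h$ of \eqref{eq:kpz}, jointly for finitely many initial conditions.

In the coordinates $(t/n^2,(x+\cc t)/n)$, the sets in Proposition~\ref{prop:close} have diameter $o(1)$. Since $h$ is continuous up to time $0$, the field $\psi_{n^2\tau}(nX-\cc n^2\tau)$ has the same limit. By \eqref{eq:constants}, this field differs from $h^n$ by a spatial shift and an additive term, both of which are $O(\alpha)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:convex}]
As before, we may assume that the data are deterministic, with $|h_0^n(X)|\le K(1+|X|)$. Since $V'$ is nondecreasing and Lipschitz, two solutions with the same noise stay ordered. This follows from Gronwall's lemma applied to $\sum_xe^{-|x|}(\phi_t(x)-\phi_t'(x))_+$.

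Let $\vartheta_M(X)=\min(1,(M+1-|X|)_+)$, and consider the initial conditions given at the lattice points by
\[
 \vartheta_Mh_0^n\pm(1-\vartheta_M)K(1+|X|).
\]
They lie above and below $h_0^n$, they converge locally uniformly, and they satisfy (G). By Theorem~\ref{thm:main}, the two solutions converge jointly to solutions $h^{M,\pm}$ of \eqref{eq:kpz} with the same noise. Let $h$ be the solution started from $h_0$ with this noise. The functions $h^{M,\pm}$ are monotone in $M$, and $\Xi(h^{M,\pm})-\Xi(h)$ solves a linear equation. By the moment bounds and the continuity estimates for that equation, both $h^{M,+}$ and $h^{M,-}$ converge to $h$ locally uniformly in probability as $M\to\infty$. This proves the claim.
\end{proof}

\appendix

\section{Periodic approximation}\label{app:periodic}

Since $V'$ is Lipschitz, Picard iteration gives a unique solution of \eqref{eq:model} in polynomially weighted spaces; see \cite[Appendix A]{DGP}. Let the initial data be deterministic, with $h_0^n(0)$ bounded, and let (G) hold with constants independent of $n$.

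Let $\varpi\colon\R\to[-n^3,n^3]$ be the $1$-Lipschitz tent map of period $N=4n^3$ that is the identity on $[-n^3,n^3]$. Let $\phi'$ solve \eqref{eq:model} with $\phi_0'=\phi_0\circ\varpi$, driven by the periodic extension of $W|_{[-N/2,N/2)}$. Assumption (G) with $\kappa/3$ in place of $\kappa$ gives \eqref{eq:data} for $\phi'_0$ and large $n$. Since $|\varpi(x)|\le|x|$, the bound $|h_0^n(X)|\le C(1+|X|)$ is also preserved.

The data and the noises of $\phi$ and $\phi'$ agree on $[-n^3,n^3]$. Gronwall's lemma therefore gives
\[
 \E\sup_{t\le Tn^2}\sum_xe^{-|x|}|\phi_t(x)-\phi_t'(x)|\le n^Ce^{CTn^2-n^3}.
\]
So $\phi-\phi'$ tends to $0$ in probability, uniformly on $[0,Tn^2]\times[-n^2,n^2]$.

\section{The lattice stochastic heat equation}\label{app:she}

Let $P_s$ be the law at time $s$ of the random walk with generator $\cA$ started at $0$. Its mean is $\cc s$. For every $A>0$ and $i=0,1$,
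\begin{equation}\label{eq:kernel}
 |\nabla^iP_s(z)|\lesssim_A(1+s)^{-(1+i)/2}\exp\big(-A|z-\cc s|/\sqrt{1+s}\big).
\end{equation}
To see this, write
\[
 P_s(z)=\frac1{2\pi}\int_{-\pi}^\pi\exp\big\{-wz+sa_+(e^w-1)+sa_-(e^{-w}-1)\big\}\dd k,\qquad w=\mu+\mathrm ik .
\]
For $|\mu|\le A$ the integrand has modulus at most $\exp(-\mu(z-\cc s)+Cs\mu^2-csk^2)$. Each gradient produces a factor $O(|\mu|+|k|)$. Now choose $\mu=\pm A/\sqrt{1+s}$.

For the periodic noise, adapted $f$, $j\ge2$ and any deterministic centers $y_s$, we have
\begin{equation}\label{eq:bdg}
 \Big\|\int\sum_{y\in\Z}f_s(y)\dd W_s(y)\Big\|_{L^j}^2\lesssim_j\Big\|\int\sum_{y\in\Z}e^{|y-y_s|/n}f_s(y)^2\dd s\Big\|_{L^{j/2}} .
\end{equation}
This follows from the Burkholder--Davis--Gundy inequality, and the Cauchy--Schwarz inequality on each residue class modulo $N$.

Below, $Z^\circ=\Xi(\psi^\circ)$ solves the equation in \eqref{eq:lshe}, started at time $0$ from deterministic data that need not be periodic. The mild formulation, \eqref{eq:kernel}, \eqref{eq:bdg} and Gronwall's lemma show that for $t\le Tn^2$ and any $y_0$
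\begin{equation}\label{eq:moments}
 |Z_0^\circ(y)|\lesssim e^{C|y-y_0|/n}\quad\Longrightarrow\quad\|Z_t^\circ(x)\|_{L^j}\lesssim_je^{C|x+\cc t-y_0|/n}.
\end{equation}

\begin{lemma}\label{lem:tails}
Let $t\le Tn^2$, $x\in\Z$ and $A\ge0$. If $|\psi_0^\circ(y)|\le A+K|y-x-\cc t|/n$ for all $y$, then $|\psi^\circ_t(x)|\le A+\kappa\log n$ w.h.p.
\end{lemma}

\begin{proof}
If $\theta=0$, then $\psi_t^\circ(x)$ is Gaussian with bounded variance, and its mean is at most $A+C$ in absolute value. So let $\theta\ne0$. By the Feynman--Kac formula,
\[
 e^{\theta\psi_t^\circ(x)}=\mathbf E_x\Big[e^{\theta\psi_0^\circ(X_t)}\exp\Big(\beta\int_0^t\dd W_s(X_{t-s})-\beta^2t/2\Big)\Big],
\]
where $\mathbf E_x$ averages over the random walk $X$. The right hand side is positive and monotone in the data. So it suffices to treat $\theta\psi_0^\circ(y)=\pm|\theta|K|y-x-\cc t|/n$ and to show that $F=\theta\psi_t^\circ(x)$ satisfies $|F|\le|\theta|\kappa\log n$ w.h.p. The upper tail follows from \eqref{eq:moments}.

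For the lower tail we use an argument of Paouris and Valettas \cite{PV}. By H\"older's inequality, $F$ is a convex function of $W$. Let $\mathrm N$ be the standard normal distribution function. By Ehrhard's inequality \cite{Eh}, the map $y\mapsto\mathrm N^{-1}(\PP(F\le y))$ is concave. We have $\E e^F\ge c$ and $\E e^{2F}\le C$. So the Paley--Zygmund and Markov inequalities give constants $C',c'>0$ with
\[
 \PP(F\le-C')\le1-2c',\qquad\PP(F\le C')\ge1-c'.
\]
Concavity then implies $\PP(F\le-y)\le\mathrm N(C-cy)$ for $y\ge C'$. This is negligible for $y=|\theta|\kappa\log n$.
\end{proof}

The last lemma is the usual argument of \cite[Section 4]{BG}, carried out in a moving frame.

\begin{lemma}\label{lem:limit}
Suppose that $\psi_0^\circ(nX)\to h_0(X)$ locally uniformly and that $|\psi_0^\circ(nX)|\le C(1+|X|)$. Then $\psi^\circ_{n^2\tau}(nX-\cc n^2\tau)$ converges in law, locally uniformly, to the solution of \eqref{eq:kpz} started from $h_0$. Finitely many such solutions converge jointly, and the limits are driven by the same noise.
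\end{lemma}

\begin{proof}
The deterministic part of the mild formula for $Z^\circ$ converges locally uniformly, by the central limit theorem and \eqref{eq:kernel}. To control the stochastic convolution, take two points in a compact set of the rescaled coordinates, with $t\le t'$ and
\[
 1+|t'-t|^{1/2}+|x'+\cc t'-x-\cc t|\le d\le n .
\]
For $t-s\ge d^2$, write $P_{t'-s}=P_{t'-t}*P_{t-s}$ and use the gradient bound in \eqref{eq:kernel}. For the other times, estimate the two kernels separately. By \eqref{eq:bdg} and \eqref{eq:moments}, the increment is $O((d/n)^{1/2})$ in every $L^j$. The equation then shows that the oscillation over a unit time interval is $O(\alpha)$ in every $L^j$. Kolmogorov's criterion gives tightness.

For $f\in C_c^\infty(\R)$ put $f_t(x)=f((x+\cc t)/n)$. By \eqref{eq:constants},
\[
 (\partial_t+\cA^*)f_t(x)=\frac{1}{2\sigma^2n^2}f''\Big(\frac{x+\cc t}n\Big)+O(n^{-5/2}).
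\]
The martingale part of $n^{-1}\sum_xf_t(x)Z_t^\circ(x)$ is $\alpha n^{-1}\sum_x\int f_t(x)(1+\theta Z_t^\circ(x))\dd W_t(x)$. Consider it together with the Gaussian martingales $\alpha n^{-1}\sum_x\int f_t(x)\dd W_t(x)$. All brackets are Riemann sums, and they pass to the limit by \eqref{eq:moments}. So along any convergent subsequence the Gaussian martingales converge to a white noise $\xi$, and each limit point $Z$ is a weak solution of
\[
 \partial_\tau Z=(2\sigma^2)^{-1}\Delta Z+(1+\theta Z)\xi,\qquad Z(0,\cdot)=\Xi(h_0),
\]
with exponentially bounded moments. Such solutions are pathwise unique \cite{Sh}, and $1+\theta Z$ is strictly positive \cite{Mu}. Applying $\Xi^{-1}$ completes the proof.
\end{proof}

\end{document}
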